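\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\im}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\St}{\mathrm{St}}

\begin{document}

\title{On the asymptotic stability of solitary waves\\ in the three dimensional Soler model}
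\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Lorentz invariant nonlinear Dirac equation in $\R^3$ with scalar self-interaction and no potential. For an explicit class of saturable nonlinearities we prove that there are weakly relativistic solitary waves, with one or two frequencies, which are orbitally and asymptotically stable under all small $H^3$ perturbations. No symmetry is imposed and no spectral hypothesis is left unverified. For the cubic nonlinearity, whose weakly relativistic waves are unstable, the same conclusions hold exactly on a Lipschitz hypersurface of nearby data.
\end{abstract}

\noindent{\bf Keywords:} Nonlinear Dirac equation, Soler model, solitary waves, asymptotic stability.

\section{Introduction}

We study the Soler model
\begin{equation}\label{eq:NLD}
\im\partial_t\psi=D_c\psi-g([\psi])\beta\psi,\qquad \psi(0)=\psi_0,\qquad (t,x)\in\R\times\R^3,
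\end{equation}
for a $\C^4$-valued $\psi$. Here $c$ is the speed of light, $\mu=c^2/2$ is the rest energy, and
\[
D_c=-\im c\,\alpha\cdot\nabla+\mu\beta,\qquad
\alpha_j=\begin{pmatrix}0&\sigma_j\\ \sigma_j&0\end{pmatrix},\qquad
\beta=\begin{pmatrix}I_2&0\\0&-I_2\end{pmatrix},
\]
with $\sigma_j$ the Pauli matrices. With $*$ the conjugate transpose, we write
\[
[\zeta,\zeta']=\Re(\zeta^*\beta\zeta'),\qquad [\zeta]=[\zeta,\zeta],\qquad J=\im\beta,\qquad \Hy=\{\zeta\in\C^4:[\zeta]=1\}.
\]
The space $H^{k,s}$ has norm $\|\langle x\rangle^su\|_{H^k}$, and $L^{2,s}=H^{0,s}$.

We will take $c$ large. This is a weak coupling condition, because $\psi(t/\mu,2x/c)$ solves
\begin{equation}\label{eq:unit}
\im\partial_t\psi=-\im\alpha\cdot\nabla\psi+\beta\psi-\kappa\,g([\psi])\beta\psi,\qquad \kappa=2/c^2 .
\end{equation}
Our hypotheses concern only a scalar nonlinear Schr\"odinger equation (NLS). We will verify them in examples.

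\begin{itemize}
\item[(H1)] $g\in C^\infty(\R,\R)$ vanishes at $0$.

\item[(H2)] The equation $-\Delta Q+Q=g(Q^2)Q$ has a positive radial Schwartz solution $Q$. Setting
\[
V=g(Q^2),\quad W=2Q^2g'(Q^2),\quad L_-=-\Delta+1-V,\quad L_+=L_--W,
\]
we have $\ker L_+=\operatorname{span}\{\partial_1Q,\partial_2Q,\partial_3Q\}$ and $\int Q\,L_+^{-1}Q\,dx\ne0$.

\item[(H3)] $L_-$ has no eigenvalue in $(0,1]$ and no resonance at $1$.
\end{itemize}
Let $R_\pm(\lambda)=(1-\Delta\mp\lambda)^{-1}:L^{2,2}\to L^{2,-2}$, extended by continuity from $\Im\lambda>0$ to $\Im\lambda\ge0$. We call such a $\lambda$ a \emph{mode} if the system
\begin{equation}\label{eq:mode}
a_\pm=R_\pm(\lambda)\big(Va_\pm+\tfrac12W(a_++a_-)\big)
\end{equation}
has a nonzero solution in $L^{2,-2}$. Thus the modes are the eigenvalues and resonances of the NLS linearization
\[
\mathcal H=\begin{pmatrix}L_--W/2&-W/2\\ W/2&-L_-+W/2\end{pmatrix}.
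\]
We assume one of the following.
\begin{itemize}
\item[(H4)] The only mode is $0$.
\item[(H4$'$)] The modes are $0$ and an algebraically simple eigenvalue $\im\nu$ of $\mathcal H$, with $\nu>0$.
\end{itemize}

\begin{proposition}[Solitary waves]\label{prop:waves}
Assume {\rm(H1)--(H2)}. For $c$ large and $(\omega,v)\in\R\times\R^3$ near $(1,0)$ there are $4\times4$ matrix functions $M_{\omega,v}$ such that
\begin{equation}\label{eq:waves}
M_{\omega,v}(x-y-vt)\,e^{-J\vartheta t}\zeta,\qquad \vartheta=\vartheta(\omega,v):=(\mu-\omega)\sqrt{1-|v|^2/c^2},
\end{equation}
solves \eqref{eq:NLD} for all $y\in\R^3$ and $\zeta\in\Hy$. The map $(1/c,\omega,v)\mapsto M_{\omega,v}\in H^{6,6}$ extends to a $C^3$ map near $(0,1,0)$. At $1/c=0$ its value is $Q_\omega(x)e^{Jv\cdot x/2}$, where $Q_\omega$ is real and radial, $Q_1=Q$ and $L_+\partial_\omega Q_\omega|_{\omega=1}=-Q$.
\end{proposition}

For $v=0$ and $\zeta\in\C^2\times\{0\}$, \eqref{eq:waves} is Soler's standing wave \cite{Soler} with frequency $\mu-\omega$. For general $\zeta$ it is the bi-frequency wave of Boussa\"id and Comech \cite{BC18}, which contains both frequencies $\pm(\mu-\omega)$. Our main result is the following.

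\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H4)} and fix $\zeta_*\in\Hy$. There are $\delta_0,\epsilon_0,C>0$ with the following property. Let $c\ge1/\delta_0$, $\zeta_0\in\Hy$, $|\omega_0-1|+|v_0|+|\zeta_0-\zeta_*|\le\delta_0$, and
\[
\epsilon:=\|\psi_0-M_{\omega_0,v_0}\zeta_0\|_{H^3}\le\epsilon_0 .
\]
Then the solution of \eqref{eq:NLD} exists for all $t\ge0$ and
\[
\psi(t)=M_{\omega(t),v(t)}(\cdot-y(t))\,e^{-J\theta(t)}\zeta(t)+\eta(t),
\]
where the parameters are $C^1$, $\zeta(t)\in\Hy$, $\dot\theta=\vartheta(\omega,v)$, and
\begin{equation}\label{eq:bounds}
\begin{aligned}
&\|\eta\|_{L^\infty_tH^3}+\|\eta\|_{L^2_tL^\infty}+\|(\omega-\omega_0,v-v_0,\zeta-\zeta_0)\|_{L^\infty_t}\le C\epsilon,\\
&\|(\dot\omega,\dot v,\dot y-v,\dot\zeta)\|_{L^1_t}\le C\epsilon^2 .
\end{aligned}
\end{equation}
As $t\to+\infty$, $(\omega,v,\zeta)$ has a limit $(\omega_+,v_+,\zeta_+)$ and $\dot y\to v_+$. There is $\eta_+$ with $\|\eta_+\|_{H^3}\le C\epsilon$ such that
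\begin{equation}\label{eq:asym}
\lim_{t\to+\infty}\big\|\psi(t)-M_{\omega_+,v_+}(\cdot-y(t))\,e^{-J\theta(t)}\zeta_+-e^{-\im tD_c}\eta_+\big\|_{H^3}=0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:examples}
Let $g_n$ satisfy {\rm(H1)}, be nondecreasing on $[0,\infty)$, and converge to $4\cdot\mathbf 1_{(1,\infty)}$ in $C^1_{\rm loc}([0,\infty)\setminus\{1\})$. Then {\rm(H2)--(H4)} hold for $g=g_n$ for all large $n$.
\end{theorem}

Examples are $g_n(s)=4s^{2n}/(1+s^{2n})$ and, if a cubic term is wanted, the same function plus $s/n$. For $\zeta_0\in\C^2\times\{0\}$ we have $e^{-J\theta}\zeta_0=e^{-\im\theta}\zeta_0$. So the two theorems give an unconditional statement.

\begin{corollary}\label{cor:main}
Let $g(s)=4s^{2n}/(1+s^{2n})$ with $n$ large, and let $0<\kappa<\kappa_0(n)$. For $E$ in an open interval containing $1-\kappa$, equation \eqref{eq:unit} has a nonzero standing wave $e^{-\im Et}\Phi_E$ such that, whenever $\|\psi_0-\Phi_E\|_{H^3}$ is small enough,
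\[
\sup_{t\ge0}\ \inf_{\theta,y}\|\psi(t)-e^{-\im\theta}\Phi_E(\cdot-y)\|_{H^3}\le C\|\psi_0-\Phi_E\|_{H^3}.
\]
Each such solution resolves into a nearby solitary wave and a free Dirac wave, as in \eqref{eq:asym}.
\end{corollary}

For Soler's original nonlinearity $g(s)=s$, the constant $\kappa$ can be scaled out of \eqref{eq:unit}, and large $c$ means that the frequency is close to the mass. These standing waves are linearly unstable \cite{CGG}. We show that there is exactly one unstable direction at the nonlinear level. Let
\[
\mathcal O=\{M_{1,0}(\cdot-y)e^{-J\theta}\zeta_*:\ y\in\R^3,\ \theta\in\R\}.
\]

\begin{theorem}\label{thm:cubic}
Let $g(s)=s$, or more generally assume {\rm(H1)--(H3)} and {\rm(H4$'$)}. Fix $\zeta_*\in\Hy$. There are a closed real hyperplane $\mathcal E\subset H^3$, a vector $Y\in H^3\setminus\mathcal E$ and $\delta_0,\epsilon_0,\epsilon_1>0$ with the following property. For every $c\ge1/\delta_0$ there is a real Lipschitz function $h$ on $\{u\in\mathcal E:\|u\|_{H^3}\le\epsilon_0\}$, with $|h(u)|\le\|u\|_{L^2}$, such that for
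\[
\psi_0=M_{1,0}\zeta_*+u+sY,\qquad s\in[-\epsilon_0,\epsilon_0],
\]
we have this alternative.
\begin{itemize}
\item[(1)] If $s=h(u)$, the conclusions of Theorem \ref{thm:main} hold with $(\omega_0,v_0,\zeta_0)=(1,0,\zeta_*)$, and $\operatorname{dist}_{L^2}(\psi(t),\mathcal O)\le\epsilon_1/2$ for all $t\ge0$.
\item[(2)] If $s\ne h(u)$, then $\operatorname{dist}_{L^2}(\psi(t),\mathcal O)\ge\epsilon_1$ at some $t>0$.
\end{itemize}
\end{theorem}

\begin{remark}
The constants in Theorems \ref{thm:main} and \ref{thm:cubic} do not depend on $c$, and $\zeta_*$ need not be close to $\C^2\times\{0\}$. If both $\C^2$ components of $\zeta_0$ are nonzero, so are those of $\zeta_+$ for small $\epsilon$. Hence, under (H4), every neighborhood of the standing wave contains an open set of data whose limit has two frequencies.
\end{remark}

\begin{remark}
We do not treat waves far from the nonrelativistic limit, nor ground states $Q$ with internal modes. In particular we say nothing on the cubic waves with frequency below about $0.936$ times the mass, for which there is partial numerical evidence of spectral stability, see \cite{BCK}.
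\end{remark}

The Soler model was proposed as a theory of particles held together by their own field, so the stability of its solitary waves has been a basic question since \cite{Soler}; see for instance \cite{SV}. The energy is indefinite, with infinitely many directions of each sign, and the Lyapunov method of \cite{GSS} does not apply. Much of the rigorous nonlinear theory has therefore dealt with small waves bound by an external potential, starting with \cite{Bo}. In that setting Cuccagna and Tarulli \cite{CT} proved, under a Fermi Golden Rule hypothesis, that each small $H^4$ solution splits into one standing wave and radiation. Their theorem does not decide the stability of any given wave. They also observe that without the potential the standing waves lie in a larger family of solutions, tied to eigenvalues that do not couple to radiation. That is the case treated here.

Without a potential, the closest result is due to Boussa\"id and Cuccagna \cite{BCu}. They prove asymptotic stability in three dimensions for perturbations in a symmetry class, assuming spectral properties of the Dirac linearization. In one dimension, \cite{CPS} treats perturbations with a parity restriction and relies on numerical spectral information, while \cite{PS} proves orbital stability for the integrable massive Thirring model. Spectral stability of weakly relativistic standing waves is proved for certain power nonlinearities in \cite{BC19}. The linearization at three dimensional bi-frequency waves is studied in \cite{BCK}, where it is stressed that a general stability theorem has to include them. To our knowledge, Corollary \ref{cor:main} is the first proof that a solitary wave of a Lorentz invariant nonlinear Dirac equation in three dimensions is nonlinearly stable. Theorem \ref{thm:cubic} is a Dirac counterpart of the theorems of Schlag \cite{Sch} and Beceanu \cite{Be12} on the cubic NLS.

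We now describe the mechanism. In a frame that follows the wave, the perturbation solves
\[
\dot w=\cA(t)w+Bw+f,
\]
where $\cA(t)$ is the free Dirac generator in that frame and $B$ is a fixed potential. As $c\to\infty$, the linear part formally averages to an operator $\cL$ made of $\mathcal H$ and three copies of $L_-$. The proof rests on three facts.

First, the generalized kernel of $\cL$ has dimension $14$, and so does the family \eqref{eq:waves}. Hence every neutral direction is a modulation parameter with a quadratic equation. This includes the directions that appear as embedded eigenvalues in the Dirac linearization at a standing wave.

Second, the Duhamel operator of $\cA(t)$ converges to that of the Schr\"odinger equation \emph{in norm} between weighted spaces, uniformly on all time intervals. The Dirac flow gains no derivatives. However, frequencies above $N$ leave the wave with speed at least of order $\min(N,c)$, and this is enough. We can therefore transfer estimates from $\cL$ without studying the spectrum of the Dirac linearization, which in general is not autonomous.

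Third, for a step nonlinearity $V$ is a square well and $W$ is a measure on a sphere. Then (H4) reduces to a few elementary inequalities.

The modulation scheme is the standard one \cite{SW,Cu,GNT}. Comparing Duhamel operators in moving frames, and damping the discrete modes artificially, are ideas of Beceanu \cite{Be11}; see \cite{NS,CJ} for Klein--Gordon versions. Bifurcation of Dirac waves from NLS ground states goes back to \cite{Ou}. Step nonlinearities are used in optics \cite{Ka}. A window without internal modes was found numerically by Petrov \cite{Pe} for another three dimensional NLS.

\section{Notation and coordinates}

\subsection{Notation}

We regard $L^2(\R^3,\C^4)$ as a real Hilbert space, with
\[
\langle u,w\rangle=\Re\int u^*w\,dx,\qquad \Omega(u,w)=\langle\im u,w\rangle=\int[Ju,w]\,dx .
\]
Note that $J^2=-1$, $J^*=-J$, $J\alpha_j=-\alpha_jJ$, and that $e^{J\theta}$ preserves $[\cdot,\cdot]$. With $F(u)=g([u])u$, equation \eqref{eq:NLD} reads
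\[
\partial_t\psi=\cX(\psi):=-\im D_c\psi+JF(\psi).
\]
Since $F$ is Lipschitz on bounded subsets of $H^3$, the equation is locally well posed in $H^3$, and a solution continues as long as this norm is bounded. The real derivative of $F$ is $F'(u)w=g([u])w+2g'([u])[u,w]u$. So $\im\cX'(u)$ is symmetric, that is,
\begin{equation}\label{eq:ham}
\Omega(\cX'(u)w,w')+\Omega(w,\cX'(u)w')=0 .
\end{equation}
We also use the following conventions.
\begin{itemize}
\item $\cG_{\theta,y}u=e^{J\theta}u(\cdot+y)$. This operator is unitary, preserves $\Omega$, and commutes with $F$ and with derivatives.
\item $\|u\|_\loc=\|u\|_{L^{2,-2}}$, $X_T=L^2((0,T),L^{2,-2})$ and $X_T'=L^2((0,T),L^{2,2})$.
\item From Sect.~\ref{sec:coord} on, $\zeta_*\in\Hy$ is fixed, $\delta>0$ is small and $c\ge1/\delta$. Constants $C$ and $O(\cdot)$ depend only on $g$, $Q$ and $\zeta_*$.
\end{itemize}

\subsection{Proof of Proposition \ref{prop:waves}}

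Let $\varepsilon=1/c$ and $M=\phi+\varepsilon(\alpha\cdot\mathbf k)J$, with $\phi$ a real radial function and $\mathbf k$ a real radial vector field. Then $M^*=M$ and $M\beta M=(\phi^2-\varepsilon^2|\mathbf k|^2)\beta$. So $\psi=Me^{-J(\mu-\omega)t}\zeta$ has $[\psi]=\phi^2-\varepsilon^2|\mathbf k|^2$ for every $\zeta\in\Hy$. It solves \eqref{eq:NLD} if
\[
(\mu-\omega)M\beta=(D_c-\widetilde V\beta)M,\qquad \widetilde V=g(\phi^2-\varepsilon^2|\mathbf k|^2).
\]
Radial fields have no curl, so $(\alpha\cdot\nabla)(\alpha\cdot\mathbf k)=\dv\mathbf k$. Comparing the coefficients of $\beta$ and of $\alpha$ gives
\begin{equation}\label{eq:profile}
\dv\mathbf k+(\omega-\widetilde V)\phi=0,\qquad \mathbf k+\nabla\phi-\varepsilon^2(\omega+\widetilde V)\mathbf k=0 .
\end{equation}
The left sides define a smooth map from radial pairs in $H^{10,10}$ to radial pairs in $H^{9,10}$. For $(\varepsilon,\omega)=(0,1)$ it vanishes at $(Q,-\nabla Q)$, with derivative
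\[
(\phi,\mathbf k)\mapsto(p,\mathbf p)=\big(\dv\mathbf k+(1-V-W)\phi,\ \mathbf k+\nabla\phi\big).
\]
This derivative is invertible. Indeed $L_+\phi=p-\dv\mathbf p$ has a unique radial solution in $H^{10,10}$, by (H2) and the Fredholm alternative. Then $\mathbf k=\mathbf p-\nabla\phi$ and $\dv\mathbf k$ are in $H^{9,10}$ and $\operatorname{curl}\mathbf k=0$, so $\mathbf k\in H^{10,10}$. The implicit function theorem gives $M=M_\omega$, smooth in $(\varepsilon,\omega)$. At $\varepsilon=0$ it is a scalar solution $Q_\omega$ of $-\Delta Q_\omega+\omega Q_\omega=g(Q_\omega^2)Q_\omega$.

Now let $\gamma=(1-\varepsilon^2|v|^2)^{-1/2}$ and
\[
\Lambda_vx=x+\frac{\gamma^2\varepsilon^2}{\gamma+1}(v\cdot x)v,\qquad
S_v=\sqrt{\frac{\gamma+1}2}\Big(1+\frac{\gamma\varepsilon}{\gamma+1}\,\alpha\cdot v\Big).
\]
The Lorentz boost $S_v\psi(\gamma(t-\varepsilon^2v\cdot x),\Lambda_v(x-vt))$ of a solution is a solution. Since $\gamma(t-\varepsilon^2v\cdot x)=t/\gamma-\gamma\varepsilon^2v\cdot(x-vt)$, we obtain \eqref{eq:waves} with
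\[
M_{\omega,v}(x)=S_vM_\omega(\Lambda_vx)\,e^{J\gamma(\frac12-\varepsilon^2\omega)v\cdot x}.
\]
Each derivative in the parameters costs at most one derivative and one power of $x$. This gives the stated regularity. \qed

\subsection{Coordinates}\label{sec:coord}

Fix a chart of $\Hy$ at $\zeta_*$. Then $q=(\omega,v,y,\zeta)$ has $14$ real coordinates $q_j$, and $\partial_j\Psi$ below means $\partial\Psi/\partial q_j$. Set
\[
\Psi(\theta,q)=M_{\omega,v}(\cdot-y)e^{-J\theta}\zeta,\qquad
\mathcal P_\delta=\{q:\ |\omega-1|+|v|+|\zeta-\zeta_*|\le\delta\}.
\]
The matrix $Q_\omega e^{Jv\cdot x/2}$ commutes with $J$. So Proposition \ref{prop:waves} gives, uniformly in $\theta\in\R$ and $q\in\mathcal P_\delta$, with $\cG=\cG_{\theta,y}$,
\begin{equation}\label{eq:approx}
\cG\Psi=Q\zeta_*+O(\delta),\qquad \cG\partial_j\Psi=Z_j+O(\delta),\qquad \cG\partial_j\partial_k\Psi=O(1)\qquad\text{in }H^{3,6}.
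\end{equation}
To describe the $Z_j$, let $\Pi=\operatorname{span}_\R\{\zeta_*,J\zeta_*\}$ and let $\Pi^\perp$ be its orthogonal complement for $[\cdot,\cdot]$. The pair $\zeta_*,J\zeta_*$ is orthonormal for this form. Hence $\C^4=\Pi\oplus\Pi^\perp$, both summands are $J$-invariant, and $[\cdot,\cdot]$ is nondegenerate on $\Pi^\perp$. For a suitable chart the $Z_j$ are
\begin{equation}\label{eq:Z}
\partial_\omega Q_\omega|_{\omega=1}\,\zeta_*,\quad QJ\zeta_*,\quad -\partial_{x_l}Q\,\zeta_*,\quad \tfrac12x_lQJ\zeta_*\quad(l=1,2,3),\quad Q\xi,
\end{equation}
with $\xi$ running over a basis of $\Pi^\perp$. Let $\cT$ be their real span.

\begin{lemma}\label{lem:coord}
The matrix $\Omega(Z_j,Z_k)$ is invertible. If $q'\in\mathcal P_\delta$ and $\|\psi-\Psi(\theta,q')\|_{L^2}\le\delta$, there is a unique $q$ near $q'$ such that
\begin{equation}\label{eq:orth}
\Omega(\psi-\Psi(\theta,q),\partial_j\Psi(\theta,q))=0\quad\text{for all }j .
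\end{equation}
It is $C^1$ in $(\theta,\psi)\in\R\times L^2$, and $|q-q'|\le C\|\psi-\Psi(\theta,q')\|_{L^2}$.
\end{lemma}

\begin{proof}
By parity and by $\Pi\perp\Pi^\perp$, the matrix splits into blocks. The first two vectors in \eqref{eq:Z} pair to $-\int QL_+^{-1}Q\ne0$. The third and fourth, with the same $l$, pair to $\frac14\|Q\|_{L^2}^2$. On $Q\Pi^\perp$ the form is $\|Q\|_{L^2}^2[J\cdot,\cdot]$, which is nondegenerate. The other claims follow from the implicit function theorem, with uniform constants by \eqref{eq:approx}.
\end{proof}

\section{The effective linearization}

From now on we assume (H1)--(H3) and either (H4) or (H4$'$). Define
\[
\cL=\cL_0+B,\qquad \cL_0=J(\Delta-1),\qquad B=JF'(Q\zeta_*).
\]
For $w=w_1\zeta_*+w_2J\zeta_*+w^\perp$, with $w_1,w_2$ real and $w^\perp$ valued in $\Pi^\perp$, we have
\begin{equation}\label{eq:L}
\cL w=(L_-w_2)\zeta_*-(L_+w_1)J\zeta_*-JL_-w^\perp .
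\end{equation}
Since $Q>0$, we have $L_-\ge0$ and $\ker L_-=\operatorname{span}\{Q\}$. With (H2) and $L_-(x_lQ)=-2\partial_{x_l}Q$, this gives $\cL\cT\subset\ker\cL\subset\cT$.

Let $P_0$ be the projection onto $\cT$ along its $\Omega$-orthogonal complement. It commutes with $\cL$, because $\im\cL$ is symmetric. Under (H4) set $P_1=0$ and $\nu=0$. Under (H4$'$), $\nu$ is a simple eigenvalue of $\cL$, whose $\Pi$-block is similar to $-\im\mathcal H$. We then let $Y$ be an eigenfunction and $P_1$ the Riesz projection onto $\R Y$. In both cases $P=P_0+P_1$ is a projection commuting with $\cL$. The ranges of $P$ and $P^*$ are finite dimensional spaces of Schwartz functions. Finally, set
\[
\widetilde B=B-(1+\nu)P,\qquad \cU_0f(t)=\int_0^te^{(t-s)\cL_0}f(s)\,ds .
\]
Since $\|e^{t\cL_0}\|_{L^{2,2}\to L^{2,-2}}\le C\langle t\rangle^{-3/2}$, the operator $\cU_0:X_T'\to X_T$ is bounded uniformly in $T$.

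\begin{lemma}\label{lem:BS}
For all $T>0$ and $w\in X_T$ we have $\|w\|_{X_T}\le C\|(1-\cU_0\widetilde B)w\|_{X_T}$.
\end{lemma}

\begin{proof}
We complexify and diagonalize $J$. For $\Re z\ge0$ let $R_0(z)=(z-\cL_0)^{-1}$, with boundary values on the imaginary axis. On the eigenspace $J=\pm\im$ we have $R_0(z)J=R_\pm(\im z)$. By the limiting absorption principle for $-\Delta$ \cite{Ag,JK}, $R_0(z)\widetilde B$ is compact on $L^{2,-2}$. It is norm continuous in $\Re z\ge0$, holomorphic in $\Re z>0$, and tends to $0$ as $|z|\to\infty$.

We claim that $1-R_0(z)\widetilde B$ is injective. If $u=R_0(z)\widetilde Bu$, then $(z-\cL+(1+\nu)P)u=0$ in distributions. Applying $P$ gives $(z+1+\nu-\cL)Pu=0$. The spectrum of $\cL$ on the range of $P$ is $\{0,\nu\}$, so $Pu=0$ and $u=R_0(z)Bu$. The $\Pi$-component of this equation is \eqref{eq:mode} with $\lambda=\im z$. The $\Pi^\perp$-component consists of scalar equations $a=R_\pm(\lambda)Va$. These have no nonzero solution for $\pm\lambda>1$, by the Agmon--Kato theorem \cite{Ag}. They have none for the other $\lambda\ne0$, by $L_-\ge0$ and (H3). So a nonzero $u$ would be an eigenfunction of $\cL$ with eigenvalue $0$ or $\nu$. Then $u=Pu=0$, which proves the claim.

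Hence $(1-R_0(z)\widetilde B)^{-1}$ is bounded on $\Re z\ge0$ and holomorphic inside. Let $f=(1-\cU_0\widetilde B)w$, extended by $0$ for $t>T$. Extend $w$ to $\R_+$ as the solution of the Volterra equation $w=f+\cU_0\widetilde Bw$. It grows at most exponentially, and for large $\Re z$ its Laplace transform is $(1-R_0(z)\widetilde B)^{-1}\widehat f(z)$. This function belongs to the Hardy space of the right half plane. The Paley--Wiener theorem gives the estimate.
\end{proof}

\section{Dispersion}

Let $\psi$ be an $H^3$ solution that starts close to $\Psi(0,q')$, with $q'\in\mathcal P_{\delta/2}$. We determine $q(t)$ by \eqref{eq:orth} and $\theta(t)$ by the differential equation $\dot\theta=\vartheta(\omega,v)$, $\theta(0)=0$. Put
\[
\eta=\psi-\Psi(\theta,q),\qquad \cG(t)=\cG_{\theta(t),y(t)},\qquad w=\cG\eta,\qquad \varphi=\cG\Psi,\qquad m=(\dot\omega,\dot v,\dot y-v,\dot\zeta).
\]
Since \eqref{eq:waves} is a solution, we have identically in $(\theta,q)$
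\begin{equation}\label{eq:inv}
\cX(\Psi)=\vartheta\,\partial_\theta\Psi+v\cdot\partial_y\Psi .
\end{equation}
Therefore
\begin{equation}\label{eq:w}
\dot w=\cA(t)w+Bw+f,
\end{equation}
where
\begin{align*}
\cA(t)&=(\dot\theta-\mu)J+\dot y\cdot\nabla-c\,\Gamma,\qquad \Gamma=e^{J\theta}(\alpha\cdot\nabla)e^{-J\theta},\\
f&=J\big(F(\varphi+w)-F(\varphi)-F'(Q\zeta_*)w\big)-\textstyle\sum_km_k\,\cG\partial_k\Psi .
\end{align*}
With time norms taken on $(0,T)$, we set
\[
\|w\|_{\St(T)}=\|w\|_{L^\infty H^3}+\|w\|_{L^2H^{3,-2}}+\|w\|_{L^2L^\infty}.
\]

\begin{proposition}[Main estimates]\label{prop:main}
Let $\delta$ be small enough, and suppose that
\begin{equation}\label{eq:boot}
q(t)\in\mathcal P_\delta\ \text{ for }t\in[0,T],\qquad \|w\|_{\St(T)}\le\delta .
\end{equation}
Then on $[0,T]$ we have
\begin{gather}
|m|\le C\|w\|_\loc^2,\qquad \|f\|_\loc\le C\delta\|w\|_\loc,\label{eq:main1}\\
\|w\|_{\St(T)}\le C\|w(0)\|_{H^3}+C\|P_1w\|_{L^2L^2}.\label{eq:main2}
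\end{gather}
\end{proposition}

This implies the global existence and the bounds \eqref{eq:bounds} in Theorem \ref{thm:main}. Indeed, fix $\delta$ and take $\delta_0=\delta/2$. By Lemma \ref{lem:coord},
\[
\|w(0)\|_{H^3}+|q(0)-(\omega_0,v_0,0,\zeta_0)|\le C\epsilon .
\]
Under (H4) we have $P_1=0$. So as long as \eqref{eq:boot} holds, $\|w\|_{\St(T)}\le C\epsilon$ and $\int_0^T|m|\,dt\le C\epsilon^2$. For $\epsilon_0\ll\delta$ this strictly improves \eqref{eq:boot}. By continuity, the solution, its decomposition and these bounds extend to all $T$.

\subsection{Proof of Proposition \ref{prop:main}}

\subsubsection{The continuous modes}

We call a $C^1$ path $(\theta,y)$ \emph{admissible} if $|\dot\theta-\mu+1|+|\dot y|\le2\delta$. The propagator of $\cA(t)$ and its Duhamel operator are
\[
U(t,s)=\cG(t)e^{-\im(t-s)D_c}\cG(s)^{-1},\qquad \cU f(t)=\int_0^tU(t,s)f(s)\,ds .
\]
We use the Klein--Gordon estimate $\|e^{\im t\langle\nabla\rangle}u\|_{L^\infty}\le C|t|^{-3/2}\|u\|_{B^{5/2}_{1,1}}$ in $\R^3$, see \cite{Br}. The spectral projections of $-\im\alpha\cdot\nabla+\beta$ are bounded on $B^{5/2}_{1,1}\supset W^{3,1}$. The scaling that leads to \eqref{eq:unit} produces a factor $\mu^{-3/2}(c/2)^3$, which is independent of $c$. Together with Sobolev's inequality this gives, uniformly for $c\ge2$,
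\begin{equation}\label{eq:disp}
\|U(t,s)u\|_{L^\infty}\le C\langle t-s\rangle^{-3/2}\|u\|_{W^{3,1}\cap H^2}.
\end{equation}

\begin{lemma}\label{lem:duhamel}
For admissible paths,
\begin{equation}\label{eq:locdec}
\|U(t,s)\|_{L^{2,2}\to L^{2,-2}}\le C\langle t-s\rangle^{-3/2}.
\end{equation}
Moreover $\|\cU-\cU_0\|_{X_T'\to X_T}\to0$ as $\delta\to0$, uniformly in $T$, in $c\ge1/\delta$ and in the path.
\end{lemma}

\begin{proof}
Let $\tau=t-s\ne0$ and $\bar v=(y(t)-y(s))/\tau$, so that $|\bar v|\le2\delta\le1/2$. The operator $U(t,s)$ is the Fourier multiplier
\begin{equation}\label{eq:symbol}
\sum_\pm e^{\im\tau p_\pm(\xi)}\,e^{J\theta(t)}\pi_\pm(\xi)e^{-J\theta(s)},
\end{equation}
where
\[
p_\pm=\mp E_c+\bar v\cdot\xi,\qquad E_c=\sqrt{\mu^2+c^2|\xi|^2},\qquad \pi_\pm=\frac12\Big(1\pm\frac{c\,\alpha\cdot\xi+\mu\beta}{E_c}\Big).
\]
The $\pi_\pm$ are fixed functions of $\xi/c$ with bounded derivatives. Let $\chi$ be a smooth cutoff, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $1\le N\le c/2$ let $\chi_N$ be the multiplier $\chi(\xi/N)$.

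\emph{High frequencies.} We have $\nabla E_c=2\xi/\langle2\xi/c\rangle$. On $|\xi|\ge N$, therefore,
\[
|\nabla E_c|\ge\sqrt2N,\qquad |\partial^\gamma\nabla E_c|\le C_\gamma|\xi|^{-|\gamma|}|\nabla E_c|.
\]
So $\nabla p_\pm/|\nabla p_\pm|^2$ and its derivatives are $O(1/N)$ there. We write $\langle U(t,s)(1-\chi_N)u,u'\rangle$ as an integral in $\xi$ and integrate by parts twice. Since $\|\widehat u\|_{H^2}\simeq\|u\|_{L^{2,2}}$, we get
\begin{equation}\label{eq:high}
\|U(t,s)(1-\chi_N)\|_{L^{2,2}\to L^{2,-2}}\le C(N\tau)^{-2}.
\end{equation}
The same bound holds for $e^{\tau\cL_0}$, with $|\xi|^2$ in place of $E_c$. Now take $N=1$ and apply \eqref{eq:disp} to $\chi_1u$, using $L^{2,2}\subset L^1$. With unitarity for $|\tau|\le1$, this proves \eqref{eq:locdec}.

\emph{Low frequencies.} On $|\xi|\le2N$ we have $\pi_\pm=\frac12(1\pm\beta)+O(N\delta)$ and $E_c=\mu+|\xi|^2+O(N^4\delta^2)$. Also $\theta(t)-\theta(s)=\tau(\mu-1+O(\delta))$. So \eqref{eq:symbol} differs by at most $C_N\delta\langle\tau\rangle$ from $e^{-J\tau(1+|\xi|^2)}$, which is the symbol of $e^{\tau\cL_0}$.

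By Young's inequality, for $\delta\le1/(2N)$,
\[
\|\cU-\cU_0\|_{X_T'\to X_T}\le\int_0^\infty\min\big\{C\langle\tau\rangle^{-3/2},\ C(N\tau)^{-2}+C_N\delta\langle\tau\rangle\big\}\,d\tau .
\]
Let $\delta\to0$ and then $N\to\infty$. The integral tends to $0$ by dominated convergence.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\delta$ be small, let the path be admissible, and let $w\in C([0,T],L^2)$ solve \eqref{eq:w} with an arbitrary source $f$. Then
\begin{equation}\label{eq:lin0}
\|w\|_{L^\infty L^2}+\|w\|_{X_T}\le C\big(\|w(0)\|_{L^2}+\|f\|_{L^1L^2+X_T'}+\|Pw\|_{L^2L^2}\big).
\end{equation}
If $w\in C([0,T],H^3)$, then
\begin{equation}\label{eq:lin3}
\|w\|_{\St(T)}\le C\big(\|w(0)\|_{H^3}+\|f\|_{L^1H^3+L^2H^{3,2}}+\|Pw\|_{L^2L^2}\big).
\end{equation}
\end{lemma}

\begin{proof}
The kernel bound \eqref{eq:locdec} is integrable and $U$ is unitary. So the $TT^*$ argument gives
\begin{equation}\label{eq:smooth}
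\|U(\cdot,s)u\|_{X_T}\le C\|u\|_{L^2},\qquad \Big\|\int_IU(0,s)f(s)\,ds\Big\|_{L^2}\le C\|f\|_{L^2(I,L^{2,2})}
\end{equation}
for all intervals $I\subset[0,T]$. With Young's and Minkowski's inequalities, it follows that $\cU$ is bounded from $L^1L^2+X_T'$ to $L^\infty L^2\cap X_T$. Duhamel's formula
\begin{equation}\label{eq:duh}
w=U(\cdot,0)w(0)+\cU(Bw+f)
\end{equation}
can be written as
\[
(1-\cU_0\widetilde B)w=U(\cdot,0)w(0)+\cU f+(1+\nu)\,\cU_0Pw+(\cU-\cU_0)Bw .
\]
We apply Lemma \ref{lem:BS} and absorb the last term by Lemma \ref{lem:duhamel}. This bounds $\|w\|_{X_T}$. Inserting that bound in \eqref{eq:duh} gives \eqref{eq:lin0}.

For $|\gamma|\le3$, $\partial_x^\gamma w$ solves \eqref{eq:w} with source $\partial_x^\gamma f+[\partial_x^\gamma,B]w$. The commutator has lower order and Schwartz coefficients, and $\|P\partial_x^\gamma w\|_{L^2}\le C\|w\|_\loc$. By \eqref{eq:lin0} and induction on $|\gamma|$ we obtain the first two norms in $\St(T)$.

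For the third, $\langle\nabla\rangle^{-6}$ maps $L^1$ into $W^{3,1}\cap H^2$. So \eqref{eq:disp} and $TT^*$ give $\|U(\cdot,s)u\|_{L^2L^\infty}\le C\|u\|_{H^3}$. This controls the contributions of the initial datum and of the $L^1H^3$ part of the source in \eqref{eq:duh}. Since $H^{3,2}\subset W^{3,1}\cap H^2$, \eqref{eq:disp} and Young's inequality show that $\cU$ maps $L^2H^{3,2}$ to $L^2L^\infty$. This controls $Bw$ and the rest of $f$.
\end{proof}

\subsubsection{The discrete modes}

We prove \eqref{eq:main1}. Let $\mathcal N=F(\Psi+\eta)-F(\Psi)-F'(\Psi)\eta$. By \eqref{eq:boot}, $|\mathcal N|\le C|\eta|^2$ pointwise. By \eqref{eq:inv},
\[
\dot\eta=\cX'(\Psi)\eta+J\mathcal N-\textstyle\sum_km_k\partial_k\Psi .
\]
Differentiating \eqref{eq:inv} in $q_j$ gives
\[
\cX'(\Psi)\partial_j\Psi=(\vartheta\,\partial_\theta+v\cdot\partial_y)\partial_j\Psi+(\partial_j\vartheta)\,\partial_\theta\Psi+(\partial_jv)\cdot\partial_y\Psi .
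\]
The last two terms lie in the span of the $\partial_k\Psi$, because $J\zeta$ is tangent to $\Hy$ at $\zeta$. So they are $\Omega$-orthogonal to $\eta$. Now differentiate \eqref{eq:orth} in time. By \eqref{eq:ham}, the terms containing $\cX'(\Psi)$ and $\vartheta\,\partial_\theta+v\cdot\partial_y$ cancel exactly, and we are left with
\[
\sum_km_k\big(\Omega(\partial_k\Psi,\partial_j\Psi)-\Omega(\eta,\partial_k\partial_j\Psi)\big)=\Omega(J\mathcal N,\partial_j\Psi).
\]
No large factor remains. By \eqref{eq:approx}, the matrix on the left is $\Omega(Z_k,Z_j)+O(\delta)$ and the right side is $O(\|w\|_\loc^2)$. This proves the bound on $m$. The bound on $\|f\|_\loc$ follows, since $\|\varphi-Q\zeta_*\|_{L^\infty}+\|w\|_{L^\infty}\le C\delta$.

In particular $|\dot y|\le|v|+C\delta^2$. Also $|\vartheta-\mu+1|\le|\omega-1|+|v|^2$. Hence the path $(\theta,y)$ is admissible.

\subsubsection{The nonlinear terms}

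We prove \eqref{eq:main2}. Using $F(0)=0$ and $F'(0)=0$, write
\[
F(\varphi+w)-F(\varphi)-F'(Q\zeta_*)w=F(w)+\mathcal Rw,
\]
\[
\mathcal R=\int_0^1\!\!\int_0^1\big(F''(\sigma\varphi+\sigma'w)\varphi-F''(\sigma Q\zeta_*)Q\zeta_*\big)\,d\sigma\,d\sigma' .
\]
The space $H^3$ is an algebra, and composition with $F''$ is Lipschitz on its bounded subsets. So $\|\mathcal R\|_{H^{3,4}}\le C\delta$ by \eqref{eq:approx} and \eqref{eq:boot}, and $\|\mathcal Rw\|_{H^{3,2}}\le C\delta\|w\|_{H^{3,-2}}$. Since $F$ vanishes to third order at $0$, Moser's inequalities give $\|F(w)\|_{H^3}\le C\|w\|_{L^\infty}^2\|w\|_{H^3}$. With \eqref{eq:main1} we conclude that
\begin{equation}\label{eq:f}
\|f\|_{L^1H^3+L^2H^{3,2}}\le C\delta\|w\|_{\St(T)} .
\end{equation}
By \eqref{eq:orth} and \eqref{eq:approx}, $|\Omega(w,Z_j)|\le C\delta\|w\|_\loc$, so $\|P_0w\|_{L^2}\le C\delta\|w\|_\loc$. We insert this and \eqref{eq:f} in \eqref{eq:lin3} and absorb the terms with a factor $\delta$. This completes the proof of Proposition \ref{prop:main}. \qed

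\subsection{Proof of the asymptotics \eqref{eq:asym}}\label{sec:asym}

Suppose that \eqref{eq:boot} holds for all $T$, with $\|w\|_{\St(\infty)}\le C\epsilon$. Then $m\in L^1(\R_+)$, so $(\omega,v,\zeta)$ converges. By \eqref{eq:duh},
\[
\cG(0)e^{\im tD_c}\eta(t)=w(0)+\int_0^tU(0,s)(Bw+f)(s)\,ds .
\]
By \eqref{eq:f}, $Bw+f\in L^1H^3+L^2H^{3,2}$ on $\R_+$. So the integral converges in $H^3$, by \eqref{eq:smooth}. Thus $e^{\im tD_c}\eta(t)\to\eta_+$ in $H^3$, and \eqref{eq:asym} follows. By \eqref{eq:disp} and density, $\|\eta(t)\|_{L^\infty}\to0$. Hence $m\to0$ and $\dot y\to v_+$. Theorem \ref{thm:main} is proved. \qed

\section{The unstable mode}

In this section we prove Theorem \ref{thm:cubic}.

\subsection{The cubic nonlinearity}

Let $g(s)=s$ and let $Q$ be the ground state. We use the following known facts.
\begin{itemize}
\item The kernel of $L_+$ is as in (H2) \cite{Kw,We}. The other condition in (H2) follows from $\|Q_\omega\|_{L^2}^2=\omega^{-1/2}\|Q\|_{L^2}^2$.
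\item Neither $L_+$ nor $L_-$ has an eigenvalue in $(0,1]$ or a resonance at $1$. This is proved in \cite{CHS} for radial functions and in \cite{LY} in general. It contains (H3).
\item Given this gap property, the eigenvalues of $\mathcal H$ outside $\{\lambda\in\R:|\lambda|>1\}$ are $0$ and one simple pair $\pm\im\nu$, and $\pm1$ are not resonances \cite{Sch}.
\item $\mathcal H$ has no real eigenvalue with $|\lambda|>1$ \cite{Kim}. An earlier, numerically assisted proof is in \cite{MS}.
\end{itemize}
To deduce (H4$'$) we must check that a real mode with $|\lambda|>1$ is an eigenvalue. Say $\lambda>1$, and let $h_\pm=Va_\pm+\frac12W(a_++a_-)$. The number $\sum_\pm\int\overline{h_\pm}a_\pm$ is real. By \eqref{eq:mode}, the smooth function $\widehat h_+$ then vanishes on $|\xi|^2=\lambda-1$. Hence $a_\pm\in L^2$, as required.

\subsection{Two lemmas}

We now assume (H1)--(H3) and (H4$'$). The term $c\,\Gamma$ in \eqref{eq:w} is large. We remove it from the equation for $Pw$ by a first order Foldy--Wouthuysen correction.

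\begin{lemma}\label{lem:ode}
Let $w$ solve \eqref{eq:w} along an admissible path, and set $\mathbf a=P(w-c^{-1}J\Gamma w)$. Then
\[
|\mathbf a-Pw|\le C\delta\|w\|_\loc,\qquad |\dot{\mathbf a}-\cL\mathbf a|\le C\big(\delta\|w\|_\loc+\|f\|_\loc\big).
\]
\end{lemma}

\begin{proof}
We have $\Gamma^*=-\Gamma$, $\Gamma J=-J\Gamma$, $\Gamma^2=\Delta$ and $\dot\Gamma=2\dot\theta J\Gamma$. For $Z$ in the range of $P^*$, $\langle\mathbf a,Z\rangle=\langle w,\widetilde Z\rangle$ with $\widetilde Z=Z-c^{-1}\Gamma JZ$. This gives the first bound. Since $2\dot\theta=c^2+O(1)$, we have in $L^{2,2}$
\[
\cA^*\widetilde Z=JZ+c\,\Gamma Z-J\Delta Z+O(\delta),\qquad
\partial_t\widetilde Z=-2c^{-1}\dot\theta\,\Gamma Z=-c\,\Gamma Z+O(\delta).
\]
The sum is $\cL_0^*Z+O(\delta)$. Hence $\frac d{dt}\langle w,\widetilde Z\rangle=\langle w,\cL^*Z\rangle+O(\delta\|w\|_\loc+\|f\|_\loc)$. Since $\langle w,\cL^*Z\rangle=\langle\cL Pw,Z\rangle$, the second bound follows.
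\end{proof}

\begin{lemma}\label{lem:chord}
Let $\Phi,\Phi'\in\mathcal O$ have parameters $(\theta,y)$ and $(\theta',y')$. Then
\[
\|P_1\cG_{\theta,y}(\Phi'-\Phi)\|_{L^2}\le C\big(\delta+\|\Phi'-\Phi\|_{L^2}\big)\|\Phi'-\Phi\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $\sigma=\min\{1,\ |y'-y|+\operatorname{dist}(\theta'-\theta,2\pi\mathbb Z)\}$. Since $e^{J\theta}M_{1,0}e^{-J\theta}=Q+O(\delta)$ in $H^1$,
\[
\cG_{\theta,y}(\Phi'-\Phi)=\big(Q(\cdot+y-y')e^{-J(\theta'-\theta)}\zeta_*-Q\zeta_*\big)+O(\delta\sigma)\quad\text{in }L^2 .
\]
The term in parentheses has norm comparable to $\sigma$ and is within $O(\sigma^2)$ of $\cT$. Since $P_1\cT=0$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cubic}}

We take $\mathcal E=H^3\cap\ker P_1$ and
\[
\delta_0=\delta,\qquad \rho=\delta^2,\qquad \epsilon_1=\delta^3,\qquad \epsilon_0=\delta^4 .
\]

\emph{Step 1: trapping or exit.} Write $\mathbf a=\mathbf a_0+aY$ with $\mathbf a_0\in\cT$. By Lemma \ref{lem:coord} and \eqref{eq:approx},
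\[
\|w(0)\|_{H^3}\le C\epsilon_0,\qquad a(0)=s+O(\delta\epsilon_0).
\]
While \eqref{eq:boot} holds, \eqref{eq:main1} and Lemma \ref{lem:ode} give $|\dot a-\nu a|\le C\delta\|w\|_\loc$. Integrating backward from $T$, we get $\|a\|_{L^2(0,T)}\le C|a(T)|+C\delta\|w\|_{X_T}$. Then \eqref{eq:main2} yields
\begin{equation}\label{eq:aT}
\|w\|_{\St(T)}\le C\big(\|w(0)\|_{H^3}+|a(T)|\big).
\end{equation}
Let $T^*\le\infty$ be the first time at which $|a|=\rho$. By \eqref{eq:aT}, \eqref{eq:main1} and continuity, the solution exists and satisfies \eqref{eq:boot}, with room to spare, up to $T^*$. Moreover
\begin{equation}\label{eq:exit}
\dot a/a\ge\nu/2\quad\text{whenever }t\le T^*\text{ and }|a(t)|\ge\epsilon_0/2 .
\end{equation}

If $T^*=\infty$ we call the solution \emph{trapped}. In that case $a\in L^2(\R_+)$, so $a(T_n)\to0$ for some $T_n\to\infty$. Then \eqref{eq:aT} gives $\|w\|_{\St(\infty)}\le C\|w(0)\|_{H^3}$. With \eqref{eq:main1} and Sect.~\ref{sec:asym}, we obtain all the conclusions in (1). In particular the solution stays within $C\epsilon_0$ of $\mathcal O$.

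If $T^*<\infty$, let $\Phi\in\mathcal O$ have parameters $(\theta(T^*),y(T^*))$. Since $\int_0^{T^*}|m|\le C\rho^2$, at time $T^*$ we have
\[
w=\cG(\psi-\Phi)+O(\epsilon_0+\rho^2),\qquad \|w\|_{L^2}\le C\rho .
\]
Suppose that $\|\psi(T^*)-\Phi'\|_{L^2}<\epsilon_1$ for some $\Phi'\in\mathcal O$. Then $\|\Phi'-\Phi\|_{L^2}\le C\rho$, and Lemmas \ref{lem:ode} and \ref{lem:chord} give
\[
\rho=|a(T^*)|\le C(\epsilon_0+\epsilon_1+\delta\rho+\rho^2)\le C\delta\rho .
\]
This is impossible for small $\delta$. So the conclusion in (2) holds.

\emph{Step 2: existence of a trapped solution.} Fix $u$. Let $I_\pm$ be the set of $s\in[-\epsilon_0,\epsilon_0]$ for which $T^*<\infty$ and $a(T^*)=\pm\rho$. By \eqref{eq:exit} we have $\pm\epsilon_0\in I_\pm$, and the exit is transversal. By continuous dependence, $I_+$ and $I_-$ are relatively open. They are disjoint, so some $s$ belongs to neither, and that solution is trapped.

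\emph{Step 3: uniqueness and the Lipschitz bound.} We use a cone argument in the style of \cite{BJ}. Let $\psi$ and $\psi'$ be trapped, with data $(u,s)$ and $(u',s')$. We claim that
\begin{equation}\label{eq:lip}
|s'-s|\le\|u'-u\|_{L^2}.
\end{equation}
Suppose not. Let $d=\cG(t)(\psi'-\psi)$, in the frame of $\psi$, and let $T_1\le\infty$ be the first time at which $\|d\|_{L^2}=\rho$. Both solutions are bounded in $H^3$ by a constant $C$. So for $t\le T_1$,
\[
\|d\|_{L^\infty}\le C\|d\|_{L^2}^{1/2}\|d\|_{H^3}^{1/2}\le C\delta .
\]
Hence $d$ solves \eqref{eq:w} with a source bounded pointwise by $C\delta|d|$. Let $\mathbf b=\mathbf b_0+bY$ be the vector that Lemma \ref{lem:ode} associates to $d$. We have $b(0)=s'-s+O(\delta\|d(0)\|_{L^2})$, and therefore $0<\|d(0)\|_{L^2}\le C|b(0)|$.

Assume that $\|d\|_{L^2}\le K|b|$ on $[0,t]$, where $t\le T_1$ and $K\delta$ is small. By Lemma \ref{lem:ode}, $|\dot b-\nu b|\le\frac\nu2|b|$ there, so
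\[
|b(t')|\le e^{-\nu(t''-t')/2}|b(t'')|\qquad\text{for }0\le t'\le t''\le t .
\]
Since $\cL^2=0$ on $\cT$, the same lemma gives
\[
|\mathbf b_0(t'')|\le C\langle t''\rangle|b(0)|+CK\delta\int_0^{t''}\langle t''-t'\rangle|b(t')|\,dt'\le C|b(t'')| .
\]
Thus $\|Pd\|_{L^2}\le C|b|$ on $[0,t]$, and \eqref{eq:lin0} yields
\[
\|d(t)\|_{L^2}\le C\big(|b(0)|+K\delta\|b\|_{L^1(0,t)}+\|b\|_{L^2(0,t)}\big)\le C_1|b(t)|,
\]
with $C_1$ independent of $K$. Choose $K=2C_1$ and then $\delta$ small. By continuity, $\|d\|_{L^2}\le K|b|$ up to $T_1$. So $b$ grows exponentially, $T_1<\infty$, and $|b(T_1)|\ge\rho/K$.

On the other hand, $\psi(T_1)$ and $\psi'(T_1)$ are within $C\epsilon_0$ of the points of $\mathcal O$ given by their own parameters $(\theta,y)$. Lemmas \ref{lem:ode} and \ref{lem:chord} then give $|b(T_1)|\le C(\epsilon_0+\delta\rho+\rho^2)\le C\delta\rho$. This contradiction proves \eqref{eq:lip}.

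So for each $u$ exactly one value $s=h(u)$ is trapped, and $h$ is Lipschitz. The solitary wave itself is trapped, so $h(0)=0$ and $|h(u)|\le\|u\|_{L^2}$. \qed

\appendix

\section{Appendix: proof of Theorem \ref{thm:examples}}

\subsection{The ground states}

Let
\[
r_0=\frac{2\pi}{3\sqrt3}\in(1.2,\,1.21),\qquad b=\frac{4r_0}{1+r_0}<2.2 .
\]
Since $\sqrt3\cot(\sqrt3r_0)=-1$, the function
\[
Q_\infty(r)=2r_0\,\frac{\sin(\sqrt3r)}{\sqrt3r}\quad(r\le r_0),\qquad Q_\infty(r)=\frac{r_0}r\,e^{r_0-r}\quad(r\ge r_0)
\]
is $C^1$. It is decreasing, with $Q_\infty(r_0)=1$ and $Q_\infty'(r_0)=-4/b$. It solves $(-\Delta+1-V_\infty)Q_\infty=0$ with $V_\infty=4\cdot\mathbf 1_{r<r_0}$. So it is a ground state for the step nonlinearity.

\begin{lemma}\label{lem:Qn}
For large $n$ there is a positive radial Schwartz solution $Q_n$ of $-\Delta Q+Q=g_n(Q^2)Q$ with $Q_n\to Q_\infty$ in $C^1_{\rm loc}$. The corresponding $V_n,W_n$ are nonnegative and are $o(1)e^{-r}$ for $r\ge r_0+1$. Moreover $V_n\to V_\infty$ boundedly almost everywhere, and $W_n\,dr\to b\,\delta_{r_0}$ weakly as measures.
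\end{lemma}

\begin{proof}
We shoot with $Q(0)=a$ near $2r_0$ and $Q'(0)=0$. For the step nonlinearity, the solution crosses the level $1$ transversally at a radius $r(a)$, which increases with $a$. After that, $rQ$ is a combination of $e^r$ and $e^{-r}$. The coefficient of $e^r$ has the sign of $1+\sqrt3\cot(\sqrt3r(a))$, which is the sign of $2r_0-a$. Also $0<Q(r_0+1)<1/2$. So for $a\ne2r_0$ the solution leaves $(-\frac12,\frac12)$ at some $r>r_0+1$, through $\frac12\operatorname{sign}(2r_0-a)$.

By Ascoli's theorem and transversality, the solutions for $g_n$ converge to these in $C^1$ on compact intervals, up to and slightly past the exit. While $|Q|\le1/2$ and $n$ is large, $u=rQ$ satisfies
\[
u''=(1-g_n(Q^2))u,\qquad \tfrac12\le1-g_n(Q^2)\le1 .
\]
In particular $|Q|$ cannot reach $1/2$ from below with zero derivative. So exit through $\frac12$ and exit through $-\frac12$ are open conditions on $a$. Both occur in any fixed neighborhood of $2r_0$ once $n$ is large. Hence there are $a_n\to2r_0$ with no exit. For these, the maximum principle gives $0<u\le Ce^{-r/\sqrt2}$ on $r\ge r_0+1$. This yields $Q_n$ and the tail bounds.

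Finally, $W_n\to0$ locally uniformly away from $r_0$, and near $r_0$ we have $W_n=(Q_n/Q_n')V_n'$. So the mass of $W_n\,dr$ tends to $4/|Q_\infty'(r_0)|=b$.
\end{proof}

\subsection{Reduction to a scalar equation}

We separate variables, writing functions as $r^{-1}u(r)$ times a spherical harmonic of degree $\ell$. For $\Im k\ge0$, the resolvent $(-\Delta-k^2)^{-1}$ acts on $u$ with kernel
\[
G^0_\ell(r,r';k)=\frac12\int_{|r-r'|}^{r+r'}e^{\im ks}\,\mathsf P_\ell\Big(\frac{r^2+r'^2-s^2}{2rr'}\Big)\,ds,
\]
where $\mathsf P_\ell$ is the Legendre polynomial. Clearly $|G^0_\ell|\le\min(r,r')$. An integration by parts and a change of variable give, respectively,
\[
|G_\ell^0|\le\frac{C_\ell}{|k|},\qquad |G^0_\ell|\le\sqrt{rr'}\int_{-1}^1\frac{|\mathsf P_\ell(t)|}{\sqrt{1-t}}\,dt .
\]
The last integral tends to $0$ as $\ell\to\infty$. Let $\mathcal C$ be the space of continuous functions on $[0,\infty)$ with norm $\sup|u|/(1+r)$. By Lemma \ref{lem:Qn},
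\begin{equation}\label{eq:large}
\|G^0_\ell(k)V_n\|_{\mathcal C\to\mathcal C}+\|G^0_\ell(k)W_n\|_{\mathcal C\to\mathcal C}\to0\quad\text{as }\ell+|k|\to\infty,\text{ uniformly in large }n .
\end{equation}

Since $\pi/2<2r_0<\pi$, the square well $-\Delta-V_\infty$ has the single simple eigenvalue $-1$ and no resonance at $0$. So $1-G^0_\ell(k)V_\infty$ is invertible on $\mathcal C$ unless $(\ell,k)=(0,\im)$. The compact operators $G^0_\ell(k)V_n$ are norm continuous in $k$ and converge to $G^0_\ell(k)V_\infty$ uniformly. Also $-\Delta-V_n\to-\Delta-V_\infty$ in the norm resolvent sense. Since $-1$ is an eigenvalue of $-\Delta-V_n$, it is the only one in a fixed neighborhood of $-1$. With \eqref{eq:large}, we conclude that for large $n$ the operator $1-G_\ell^0(k)V_n$ is invertible for all $(\ell,k)\ne(0,\im)$. This proves (H3).

For $n\le\infty$ let $G^n_\ell=(1-G^0_\ell V_n)^{-1}G^0_\ell$, and set
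\[
A^n_\ell(r,r';\lambda)=\tfrac12\big(G^n_\ell(r,r';k_+)+G^n_\ell(r,r';k_-)\big),\qquad k_\pm^2=-1\pm\lambda,\quad \Im k_\pm\ge0 .
\]
This is the kernel of $\frac12\big((L_--\lambda)^{-1}+(L_-+\lambda)^{-1}\big)$, with boundary values taken from $\Im\lambda>0$. The two poles at $\lambda=0$ cancel, so it is a holomorphic function of $\lambda^2$ in a fixed disc around $0$. For fixed $\ell$, the quotient $A^n_\ell/((1+r)(1+r'))$ is bounded and converges as $n\to\infty$, uniformly in $r,r'$ and locally uniformly in $\lambda$. Near $\lambda=0$ this follows from the maximum principle. The limit is continuous.

Let $K^n_\ell(\lambda)$ be the operator with kernel $A^n_\ell$ on $L^2(W_n\,dr)$, and let $A_\ell(\lambda)=A_\ell^\infty(r_0,r_0;\lambda)$. By Lemma \ref{lem:Qn},
\begin{equation}\label{eq:rank1}
\big\|K^n_\ell(\lambda)-A_\ell(\lambda)\,\mathbf 1\otimes\mathbf 1\big\|_{\rm HS}\to0\quad\text{locally uniformly in }\lambda,\qquad \|\mathbf 1\|_{L^2(W_ndr)}^2\to b .
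\end{equation}

\begin{lemma}\label{lem:scalar}
We have $bA_\ell(\lambda)=1$ only for $\ell=1$ and $\lambda=0$. Moreover $dA_1/d(\lambda^2)>0$ at $\lambda=0$.
\end{lemma}

\begin{proof}
Write $G_\ell(E)=G^\infty_\ell(r_0,r_0;k)$ for $E=k^2$. Then
\begin{equation}\label{eq:green}
G_\ell(E)=\Big(\frac{u_{\rm in}'}{u_{\rm in}}-\frac{u_{\rm out}'}{u_{\rm out}}\Big)^{-1}\Big|_{r=r_0},
\end{equation}
where $u_{\rm in}$ is the regular solution in the well and $u_{\rm out}$ is the exterior solution selected by $k$. If $u_{\rm in}(r_0)=0$ the value is $0$. By the spectral theorem there are nonzero positive measures $\varrho_\ell$ such that
\[
A_\ell(\lambda)=\int_{[1,\infty)}\frac{x\,d\varrho_\ell(x)}{x^2-\lambda^2},\qquad \lambda^2\notin[1,\infty).
\]
So $A_\ell$ is not real when $\lambda^2\notin\R$, and it has positive derivative in $\lambda^2\in(-\infty,1)$. For $\ell=0$, \eqref{eq:green} gives
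\[
G_0(0)=-\tfrac12\tan(\pi-2r_0)<-0.35,\qquad
G_0(-2)=\frac1{\sqrt2\,\big(1-\tan(\sqrt2r_0-\frac\pi2)\big)}<0.9,
\]
because $0.7<\pi-2r_0<0.75$ and $0<\sqrt2r_0-\frac\pi2<0.15$.

\emph{The case $\lambda^2\le1$.} Here $A_\ell(\lambda)\le A_\ell(1)=\frac12(G_\ell(0)+G_\ell(-2))$.
\begin{itemize}
\item For $\ell=0$ we get $bA_0<1.1\cdot0.55<1$.
\item For $\ell=1$ and $E=-1$, both $u_{\rm in}$ and $u_{\rm out}$ are $rQ_\infty'$. Since $Q_\infty''$ jumps by $4$ at $r_0$, \eqref{eq:green} gives $A_1(0)=G_1(-1)=1/b$. By strict monotonicity there is no other root.
\item For $\ell\ge2$ and $E\le0$ we have $\ell(\ell+1)/r^2>4$ in the well, because $4r_0^2<6$. So $u_{\rm in}$, taken positive, is convex, and $u_{\rm in}'/u_{\rm in}\ge1/r_0$ at $r_0$. Comparison with $r^{-\ell}$ gives $-u_{\rm out}'/u_{\rm out}\ge2/r_0$. Hence $bA_\ell\le br_0/3<1$.
\end{itemize}

\emph{The case $\lambda^2>1$.} The Green function below the spectrum increases with $E$ and decreases with $\ell$, so
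\[
0<G_\ell(-1-|\lambda|)\le G_0(-2)<0.9 .
\]
At $E=|\lambda|-1>0$ the function $u_{\rm in}$ is real, while $u_{\rm out}'/u_{\rm out}$ is not. By \eqref{eq:green}, $G_\ell(E)$ is then real only if it vanishes. So if $A_\ell(\lambda)$ is real, we have $bA_\ell(\lambda)<1.1\cdot0.9<1$.
\end{proof}

\subsection{Verification of (H4) and (H2)}

Suppose that, along a subsequence, $g_n$ has a mode $\lambda_n\ne0$, with a solution of \eqref{eq:mode} of degree $\ell_n$. By \eqref{eq:large} we may assume $\ell_n=\ell$ and $\lambda_n\to\lambda$. Let $u_n$ be the radial part of $a_++a_-$. The radial parts of $a_\pm$ are $\frac12G^n_\ell(k_\pm)W_nu_n$. Hence $u_n\ne0$ in $L^2(W_n\,dr)$, and $K^n_\ell(\lambda_n)u_n=u_n$. By \eqref{eq:rank1}, $bA_\ell(\lambda)=1$. Lemma \ref{lem:scalar} gives $\ell=1$ and $\lambda=0$.

The self-adjoint operator $K^n_1(0)$ fixes $u_n^0=rQ_n'$, because $L_+\partial_{x_l}Q_n=0$. Normalize $u_n$ and $u_n^0$ in $L^2(W_n\,dr)$. By \eqref{eq:rank1}, after multiplication by phases both equal $b^{-1/2}\mathbf 1+o(1)$. By \eqref{eq:rank1} and Cauchy's estimates,
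\[
0=\Big(\frac{K^n_1(\lambda_n)-K^n_1(0)}{\lambda_n^2}\,u_n,\ u_n^0\Big)_{L^2(W_ndr)}\longrightarrow b\,\frac{dA_1}{d(\lambda^2)}(0)>0 .
\]
This contradiction proves (H4).

We turn to (H2). An element of $\ker L_+$ of degree $\ell\ge1$ is a fixed vector of $K^n_\ell(0)$. For large $n$ this forces $\ell=1$, by \eqref{eq:large}, \eqref{eq:rank1} and Lemma \ref{lem:scalar}. In that sector the regular solution of the radial equation is unique up to a factor, and it is $rQ_n'$.

For $\ell=0$, note that $A^n_0(0)$ annihilates $rQ_n$ and inverts $L_-$ on its orthogonal complement. If $L_+u=0$, then $L_-u=W_nu$. So $u\perp rQ_n$ in $L^2(W_n\,dr)$, and $u=K^n_0(0)u+t\,rQ_n$ for some scalar $t$. In $L^2(W_n\,dr)$ we have $rQ_n=r_0\mathbf 1+o(1)$. Hence \eqref{eq:rank1} gives
\[
\|u\|^2=(K^n_0(0)u,u)=o(1)\|u\|^2 .
\]
Thus $W_nu=0$, then $t=0$, and $u=0$.

Finally, suppose that $L_+^{-1}Q_n$ is orthogonal to $Q_n$, and let $u$ be its radial part. From $L_-u=W_nu+rQ_n$ we get $u=K^n_0(0)u$. Here $W_nu\ne0$, since $Q_n$ is not in the range of $L_-$. For large $n$ this contradicts \eqref{eq:rank1} and $bA_0(0)<1$. So (H2) holds, and Theorem \ref{thm:examples} is proved. \qed

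\end{document}
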